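\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\Sch}{\mathcal S}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\,d\mathrm{vol}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Unstable solitons on timelike minimal submanifolds]{Concentration of unstable solitons on timelike minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\ve^2\Box u+f(u)=0$ for nonlinearities such as $f(u)=-u+u^3$. Let $Q$ be a nondegenerate radial soliton in $\R^k$; it is necessarily unstable. Given a smooth, spatially compact, timelike minimal submanifold of codimension $k$ in Minkowski space, we construct, for every small $\ve$, a solution that concentrates on it with profile $Q$. The codimension, the Morse index of $Q$ and the length of the time interval are arbitrary, and no analyticity is assumed. On curved spacetimes, and with an external potential, the result holds outside a very thin set of values of $\ve$. For integer powers this establishes the Lorentzian counterpart of the Ambrosetti--Malchiodi--Ni conjecture. The main step is a polynomial bound for a right inverse of a linearized operator with exponentially growing modes.
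\end{abstract}

\maketitle

\section{Introduction}

Consider real solutions of
\begin{equation}\label{eq}
\ve^2\Box u+f(u)=0\quad\text{in }[0,T]\times\R^n,\qquad \Box=-\pp_t^2+\Delta_x ,
\end{equation}
where $0<\ve\ll1$ and
\[
f\in C^\infty(\R),\qquad f(0)=0,\qquad f'(0)<0 .
\]
The basic example is the focusing Klein--Gordon equation, $f(u)=-u+u^3$. A decaying solution of
\begin{equation}\label{Q}
\Delta Q+f(Q)=0\quad\text{in }\R^k,\qquad 1\le k\le n,
\end{equation}
gives a solution of \eqref{eq} concentrated within distance $O(\ve)$ of a timelike plane of codimension $k$. We ask whether the plane can be replaced by a curved submanifold $\Gamma$. Conservation of energy and momentum forces the mean curvature of $\Gamma$ to vanish, so $\Gamma$ must be the world sheet of a relativistic string or membrane. The problem is to decide whether this condition is sufficient.

For stable defects, such as kinks and vortices, sufficiency has been proved in several models \cite{J,CJ,dPJM}. The proofs use the fact that the profile minimizes energy. A nonzero decaying solution of \eqref{Q} never does. The linearized equation has modes that grow like $e^{\mu t/\ve}$, and there are of the order of $\ve^{-(n-k)}$ of them. Such growth amplifies an error of any algebraic size to size one in a time $O(\ve|\log\ve|)$.

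The elliptic version of the problem is well known. Ambrosetti, Malchiodi and Ni \cite{AMN} conjectured that $\ve^2\Delta u-Wu+u^p=0$ has solutions concentrating, at least along a sequence $\ve\to0$, on each nondegenerate stationary submanifold of
\begin{equation}\label{AMN}
\int_\Gamma W^{\frac{p+1}{p-1}-\frac k2}\vol_\Gamma .
\end{equation}
This was proved for planar curves in \cite{dPKW} and for general submanifolds in \cite{MSY}. In this paper we solve the hyperbolic problem.

\subsection{Preliminaries}

Throughout, $Q\not\equiv0$ is a radial solution of \eqref{Q} that tends to zero at infinity. It then decays exponentially with all its derivatives. We assume that $Q$ is \emph{nondegenerate}: in $L^2(\R^k)$,
\[
\ker H=\operatorname{span}\{\pp_1Q,\dots,\pp_kQ\},\qquad H:=-\Delta-f'(Q).
\]
A positive solution with this property exists in the following cases.
\begin{itemize}
\item $f(u)=-u+u^p$, where $p\ge2$ is an integer and $(k-2)p<k+2$; see \cite{K,W}.
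\item $f(u)=-au+u^2-u^3$ with $0<a<\frac29$, or $f(u)=-au+u^3-u^5$ with $0<a<\frac3{16}$, for \emph{every} $k$. See \cite[Theorem 2]{LR} for $k\geq2$; the case $k=1$ is elementary.
\end{itemize}

The essential spectrum of $H$ is $[-f'(0),\infty)$. Since $\pp_1Q$ changes sign, $H$ has negative eigenvalues. Let $-\mu_1^2,\dots,-\mu_m^2$ be the distinct ones and put $\mu_0=0$. We write $\Pi_j$ for the orthogonal projection onto $\ker(H+\mu_j^2)$, and $\Pi_-=\Pi_1+\dots+\Pi_m$. The spectral theorem gives
\begin{equation}\label{gap}
\int_{\R^k}|\nabla\psi|^2-f'(Q)\psi^2\ \ge\ c\,\|(1-\Pi_0)\psi\|_{H^1}^2-C\|\Pi_-\psi\|_{L^2}^2 .
\end{equation}
The range of $\Pi_j$ is a finite-dimensional space of Schwartz functions, and $(H+\mu_j^2)^{-1}(1-\Pi_j)$ is continuous on the Schwartz space. This follows by moving the Schwartz potential $f'(Q)-f'(0)$ to the right-hand side of the equation. All these operators commute with $O(k)$.

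Let $I$ be an open interval containing $[0,T]$. We work on $\MM=I\times\Sigma$ with a smooth Lorentzian metric $g$ for which the slices $\{t\}\times\Sigma$ are spacelike. Either $\Sigma=\R^n$ and $g$ is the Minkowski metric, or $\Sigma$ is a closed $n$-manifold. We put $\MM_T=[0,T]\times\Sigma$. Derivatives $D^j$ and Sobolev norms refer to a fixed Riemannian metric.

We always assume that $\Gamma\subset\MM$ is a smooth embedded timelike submanifold of codimension $k$, without boundary, and that $\Gamma\cap\{a\le t\le b\}$ is compact whenever $[a,b]\subset I$. Its normal bundle $N\Gamma$ has Euclidean fibres and need not be trivial. Points near $\Gamma$ have \emph{Fermi coordinates} $(y,z)$, which stand for $\exp_y z$ with $y\in\Gamma$ and $z\in N_y\Gamma$.

Let $\chi(z)$ be a radial cutoff, equal to $1$ for $|z|\le\delta$ and to $0$ for $|z|\ge2\delta$, where $\delta$ is small. We extend it by zero and set
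\[
Q_\ve=\chi(z)\,Q(z/\ve).
\]
Finally, $\Sch$ denotes the space of smooth functions $U(y,\zeta)$ on $N\Gamma$ that decrease rapidly in $\zeta$ with all their derivatives, locally uniformly in $y$.

\subsection{Statement of the results}

\begin{theorem}\label{t1}
Let $\Gamma$ be as above, with zero mean curvature in Minkowski space. For each $N\ge1$ there are $C,\ve_0>0$ such that, for every $\ve\in(0,\ve_0)$, equation \eqref{eq} has a smooth solution $u_\ve$ on $[0,T]\times\R^n$, compactly supported in space, with
\begin{equation}\label{close}
\sum_{j\le N}\ve^j\|D^j(u_\ve-Q_\ve)\|_{L^\infty(\MM_T)}\le C\ve .
\end{equation}
More precisely, there are $U_1,\dots,U_J\in\Sch$, independent of $\ve$, such that
\begin{equation}\label{closer}
\|u_\ve-u_\ve^*\|_{C^N(\MM_T)}\le\ve^N,\qquad u^*_\ve:=\chi(z)\Big(Q+\sum_{j=1}^J\ve^jU_j\Big)(y,z/\ve).
\end{equation}
\end{theorem}

In particular a single real scalar equation, the $\phi^4$ model with unequal wells, realizes all such minimal submanifolds in all codimensions.

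On a curved spacetime we allow a weight. Given smooth functions $\rho>0$ and $c_0$, consider
\begin{equation}\label{eqP}
S(u):=\ve^2Pu+f(u)=0,\qquad Pu=\rho^{-1}\dv_g(\rho\nabla u)+c_0u .
\end{equation}
We call $\Gamma$ \emph{$\rho$-minimal} if it is stationary for $\int_\Gamma\rho\vol_\Gamma$. Equivalently, its mean curvature vector is $\mathbf H=\nabla^\perp\log\rho$.

\begin{theorem}\label{t2}
Let $\Sigma$ be closed and let $\Gamma$ be $\rho$-minimal. For each $N\ge1$ there are $\ve_0>0$ and a set $\RR\subset(0,\ve_0)$, with
\begin{equation}\label{thin}
|\RR\cap(0,s)|\le s^N\qquad\text{for }0<s\le\ve_0,
\end{equation}
such that for every $\ve\in(0,\ve_0)\setminus\RR$ equation \eqref{eqP} has a smooth solution on $\MM_T$ satisfying \eqref{close} and \eqref{closer}.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Sigma$ be closed, let $W>0$ be smooth on $\MM$, and let $p\ge2$ be an integer with $(k-2)p<k+2$. Suppose that $\Gamma$ is stationary for \eqref{AMN}. Then, for small $\ve$ outside a set satisfying \eqref{thin}, the equation $\ve^2\Box_gu-Wu+u^p=0$ has a smooth solution on $\MM_T$ with
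\[
u_\ve=\chi(z)\,W(y)^{\frac1{p-1}}\,Q\big(W(y)^{1/2}z/\ve\big)+O(\ve)
\]
uniformly, where $Q$ is the ground state of $\Delta Q-Q+Q^p=0$ in $\R^k$.
\end{corollary}

Minimality is also necessary; see Appendix \ref{app}. In contrast with the elliptic problem, no nondegeneracy of $\Gamma$ is required. The initial data of $u_\ve$ are selected by the proof, and we make no claim of stability. We do not know whether $\RR$ can be removed from Theorem \ref{t2}.

The proof starts from an approximate solution $u^*_\ve$ of very high order. To correct it, we invert the linearized operator $L$ with no initial or final conditions. By duality, a polynomially bounded right inverse exists unless $L$ has a \emph{quasimode}, that is, a function of compact support in spacetime that $L$ almost annihilates.

Quasimodes should be expected for some $\ve$. To leading order, the amplitude of an unstable mode solves $\ve^2\Box_\Gamma a+\mu^2a=0$. Its rays are the spacelike geodesics of $\Gamma$, and these can be trapped in a bounded time interval. We show that every quasimode has a definite part of its mass in the unstable modes, and almost none in the positive spectrum of $H$. A virial identity then shows that the $\ve$-derivative of $\ve^{-2}L$ has a strict sign on quasimodes. It follows that quasimodes belonging to different values of $\ve$ are almost orthogonal for this derivative, and a dimension count gives \eqref{thin}. In Minkowski space the exceptional values are removed by scaling.

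\subsection{Earlier work}

Timelike minimal surfaces were derived from semilinear wave equations by Jerrard \cite{J}, in codimensions one and two; see \cite{BNO} for a conditional result and \cite{CJ,GJ} for the abelian Higgs model. For focusing equations, Stuart \cite{Stu} and Yang \cite{Y} proved that \emph{stable} charged solitons follow timelike geodesics. Unstable solitons moving on straight lines are treated in \cite{NS,CM}, where the number of unstable directions is finite and fixed. We know of no earlier result for an unstable profile on a general timelike minimal submanifold of dimension at least two, even an analytic one.

Three of our tools are adapted from the work of del Pino, Jerrard and Musso on kinks \cite{dPJM}. They are the expansion in which normal shifts are determined by wave equations on $\Gamma$, the modification of the time function near $\Gamma$, and the energy estimate modulo translations.

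The exclusion of resonant $\ve$ through the monotonicity of small eigenvalues comes from the elliptic theory of Malchiodi and Montenegro \cite{MM}; see also \cite{MaM}. Our operator has no boundary conditions and no discrete spectrum, so we count quasimodes instead. Related ideas occur in scattering theory: families of almost orthogonal quasimodes in \cite{Ste}, and polynomial resolvent bounds for most frequencies in \cite{LSW}.

\section{Construction of an approximate solution}

Until Section \ref{s.mink}, we assume that $\Sigma$ is closed and that $\Gamma$ is $\rho$-minimal. We shrink $I$ around $[0,T]$ when convenient, so that all geometric quantities are uniformly controlled.

\subsection{The operator in Fermi coordinates}

The normal connection lifts each vector field on $\Gamma$ to a \emph{horizontal lift} on $N\Gamma$, whose flow maps fibres to fibres by linear isometries. Horizontal lifts therefore annihilate radial functions. They commute with the dilation $z=\ve\zeta$, with the reflection $\zeta\mapsto-\zeta$, and with $H$ and its spectral projections and resolvents, all acting in the fibre variable.

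Let $X_a$ be the lifts of a local frame of $\Gamma$, and let $\pp_i=\pp/\pp z_i$ in an orthonormal trivialization of $N\Gamma$. Then
\begin{equation}\label{metric}
\begin{gathered}
g^{-1}=g_\Gamma^{ab}\,X_a\otimes X_b+\sum_i\pp_i\otimes\pp_i+r,\\
r^{ab}=O(|z|),\qquad r^{ai},\,r^{ij}=O(|z|^2).
\end{gathered}
\end{equation}
Indeed, $X_a$ and $\pp_i$ are values of Jacobi fields along $s\mapsto\exp_y(sz)$. After parallel transport to $y$, the first equals $X_a(y,0)$ plus a tangent vector linear in $z$, up to $O(|z|^2)$. The second equals the $i$-th unit normal up to $O(|z|^2)$.

Fix a smooth positive density $d\omega$ on $\MM$ that equals $d\mathrm{vol}_\Gamma\,dz$ near $\Gamma$, and write $\rho\vol_g=\theta^2d\omega$ with $\theta>0$. The Jacobian of the Fermi map is $1-z\cdot\mathbf H+O(|z|^2)$, so $\rho$-minimality says that
\begin{equation}\label{min}
\pp_z\theta=0\quad\text{on }\Gamma .
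\end{equation}
The operator $\Box_\omega=\dv_\omega\nabla$ is symmetric in $L^2(d\omega)$, and
\begin{equation}\label{conj}
\theta P\theta^{-1}=\Box_\omega+c_1
\end{equation}
for a smooth function $c_1$.

Put $z=\ve\zeta$ and expand the coefficients of $P=\theta^{-2}\dv_\omega(\theta^2\nabla\,\cdot\,)+c_0$. By \eqref{metric} and \eqref{min} there is no term of order $\ve$:
\begin{equation}\label{expP}
\ve^2P\sim\Delta_\zeta+\ve^2P_2+\ve^3P_3+\cdots,\qquad P_2=P^h+\mathcal A .
\end{equation}
The $P_j$ are differential operators with coefficients polynomial in $\zeta$. Here $P^h$ is obtained from $\rho^{-1}\dv_\Gamma(\rho\nabla^\Gamma\cdot\,)$ by replacing vector fields with their lifts. The operator $\mathcal A$ is a combination of $\zeta_i\zeta_j\pp_{\zeta_l}\pp_{\zeta_{l'}}$, $\zeta_i\pp_{\zeta_j}$ and $1$, with coefficients depending on $y$. In particular $P_2$ preserves parity in $\zeta$.

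\subsection{Shifts and correctors}

\begin{prop}\label{p.app}
There are $U_1,U_2,\ldots\in\Sch$, with $U_1$ odd in $\zeta$, such that for each $J\ge2$ the function $u^*_\ve$ in \eqref{closer} satisfies
\begin{equation}\label{err}
\|S(u^*_\ve)\|_{C^l}\le C_{J,l}\,\ve^{J+1-l}\qquad\text{for all }l\ge0 .
\end{equation}
\end{prop}

\begin{proof}
We first work with formal power series in $\ve$ with coefficients in $\Sch$. Since $P_2Q$ is even in $\zeta$, we have $\Pi_0P_2Q=0$, and $H\phi=P_2Q$ has a solution $\phi\in\Sch$. Then $U=Q+\ve^2\phi$ satisfies $S(U)=O(\ve^3)$.

Suppose that $U=Q+O(\ve)$ and $S(U)=\ve^jE+O(\ve^{j+1})$, with $j\ge3$. For a smooth section $h$ of $N\Gamma$, let $\mathsf T U$ be the Taylor series of $U(y,\zeta+\ve^{j-2}h(y))$. Translation commutes with $U\mapsto\Delta_\zeta U+f(U)$, so
\[
S(\mathsf TU)=\mathsf TS(U)+[\ve^2P-\Delta_\zeta,\mathsf T]U .
\]
Hence, for $\phi\in\Sch$,
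\[
S(\mathsf TU+\ve^j\phi)=\ve^j\big(E+[P_2,h\cdot\nabla_\zeta]Q-H\phi\big)+O(\ve^{j+1}).
\]
By \eqref{expP},
\[
\Pi_0[P_2,h\cdot\nabla_\zeta]Q=(P^\perp h+\mathbf a h)\cdot\nabla Q .
\]
Here $P^\perp$ is the weighted wave operator of the normal connection, and $\mathbf a$ is a smooth endomorphism of $N\Gamma$. The sections $\Gamma\cap\{t=\text{const}\}$ are compact spacelike Cauchy hypersurfaces of $\Gamma$. So the linear wave equation $P^\perp h+\mathbf ah=b$ has a smooth solution for each smooth $b$; see \cite[Chapter 3]{BGP}. (If $k=n$ it is an ordinary differential equation.)

We choose $h$ so that $\Pi_0(E+[P_2,h\cdot\nabla_\zeta]Q)=0$, and then choose $\phi\in\Sch$ to cancel the term of order $\ve^j$. This step changes $U$ only at orders $\ve^{j-2}$ and higher, so the coefficients stabilize. The coefficient $U_1$ is produced at the step $j=3$ and has the form $h\cdot\nabla Q$, which is odd.

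Now truncate the series at order $J$ and multiply by $\chi$. The Taylor remainders in \eqref{expP} grow polynomially in $\zeta$ and act on rapidly decreasing functions. The cutoff contributes $O(\ve^\infty)$. Each derivative costs at most $\ve^{-1}$, and \eqref{err} follows.
\end{proof}

\subsection{The linearized operator}

In view of \eqref{conj} we study
\[
L=\theta\big(\ve^2P+f'(u_\ve^*)\big)\theta^{-1}=\ve^2\Box_\omega+V,\qquad V=f'(u^*_\ve)+\ve^2c_1 ,
\]
and its multiple
\[
K_\ve=\ve^{-2}L=\Box_\omega+q_\ve,\qquad q_\ve=\ve^{-2}V .
\]
Directly from \eqref{closer},
\begin{equation}\label{qb}
|D^jq_\ve|+|\pp_\ve^jq_\ve|\le C_j\ve^{-2-j}.
\end{equation}
Outside $\{|z|<\delta\}$ we have $V=f'(0)+O(\ve^2)$. For $|z|\le2\delta$,
\begin{equation}\label{expV}
V=f'(Q(\zeta))+\ve V_1(y,\zeta)+O(\ve^2),\qquad V_1=f''(Q)U_1\in\Sch .
\end{equation}
The function $V_1$ is odd in $\zeta$, and the remainder stays $O(\ve^2)$ after any number of horizontal derivatives.

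Let $\DD$ be $\ve^2$ times the horizontal lift of $\Box_\Gamma$. It is symmetric on $L^2(N\Gamma,d\mathrm{vol}_\Gamma\,dz)$ and commutes with $H$. By \eqref{metric} and \eqref{expV},
\begin{equation}\label{expL}
L=\DD-H+\ve L_1+\ve^2L_2,\qquad L_1=\Lambda+V_1,\qquad\text{for }|z|\le2\delta .
\end{equation}
The operator $\Lambda$ comes from the linear part of $r^{ab}$. It has order two in the fields $\ve X_a$, its coefficients are linear in $\zeta$, and it has no term of order zero. The operator $L_2$ has order two in $\ve X_a$ and $\pp_\zeta$. Its coefficients and their horizontal derivatives are $O(1+|\zeta|^2)$, uniformly in $\ve$.

\section{An adapted time function}

The energy estimates require a time function that is constant on normal fibres. The following lemma plays the role of the modified Fermi coordinates of \cite{dPJM}.

\begin{lemma}\label{l.time}
There are a smooth function $\tau$, as close to $t$ in $C^0$ as we wish, and a smooth vector field $X$, such that $\nabla\tau$ and $X$ are timelike and $X\tau=1$. Moreover, in some tube $\{|z|<\delta_0\}$ we have $\tau(y,z)=t(y)$, and $X$ is a horizontal lift.
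\end{lemma}

\begin{proof}
Let $t_\Gamma(y,z)=t(y)$. On $\Gamma$, the gradient of $t_\Gamma$ is the tangential part of $\nabla t$. Since the normal space is spacelike, this vector is timelike and lies in the same cone as $\nabla t$.

Given $\delta_1>0$, take a logarithmic cutoff $0\le\chi_*\le1$, equal to $1$ near $0$, supported in $[0,\delta_1)$, with $|s\chi_*'(s)|\le\delta_1$. Put $\tau=t+\chi_*(|z|)(t_\Gamma-t)$. Since $t_\Gamma-t=O(|z|)$,
\[
d\tau=(1-\chi_*)\,dt+\chi_*\,dt_\Gamma+O(\delta_1),
\]
which is timelike if $\delta_1$ is small.

Near $\Gamma$ let $X$ be the lift of $\nabla^\Gamma t/g(\nabla^\Gamma t,\nabla^\Gamma t)$. Join it to $\nabla\tau/g(\nabla\tau,\nabla\tau)$ by a partition of unity. This is possible because the timelike vectors with $X\tau=1$ form a convex set.
\end{proof}

Fix an open interval $I_1$ with $[0,T]\subset I_1\Subset I$, and put $\Omega=\{\tau\in I_1\}$. We may assume that $\Omega\Subset\MM$ and that $\Omega\supset[-3t_0,T+3t_0]\times\Sigma$ for some $t_0>0$. We may also assume that $d\omega=d\mathrm{vol}_\Gamma\,dz$ for $|z|<\delta_0$, and that $\Omega$ contains each normal disc of radius $\delta_0$ that it meets. The number $\delta<\delta_0/3$ will be fixed in Lemma \ref{l.coer}. Note that $X\chi=0$ and that, by \eqref{expV},
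\begin{equation}\label{XV}
|X^jV|\le C_j\qquad\text{for all }j .
\end{equation}

\section{Linear theory}

The aim of this section is the following result.

\begin{prop}\label{p.inv}
Let $N\ge1$ and $\sigma\ge0$ be integers. There is an exponent $M'=M'(n,N,\sigma)$, independent of $J$, with the following property. For each $J\geq2$ there are $C,\ve_0>0$ and a set $\RR$ satisfying \eqref{thin} such that, for $\ve\in(0,\ve_0)\setminus\RR$, there is a linear operator $\TT_\ve$ with
\[
K_\ve\TT_\ve\eta=\eta\quad\text{in }\MM_T,\qquad\|\TT_\ve\eta\|_{H^\sigma(\MM_T)}\le C\ve^{-M'}\|\eta\|_{H^\sigma(\MM_T)} .
\]
\end{prop}

We first fix notation. All functions are real and $\ve$ is small. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\MM,d\omega)$ or of $L^2(N\Gamma,d\mathrm{vol}_\Gamma\,dz)$, and
\[
\|v\|_{H^l_\ve}=\sum_{j\le l}\ve^j\|D^jv\| .
\]
A subscript $\la$ means that the measure is multiplied by $e^{-\la\tau}$, where $\tau=t(y)$ on $N\Gamma$. Constants that depend on $\la$ are written $C_\la$, until $\la$ is fixed.

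Let $Y_i$ be the lifts of finitely many vector fields that span $T\Gamma$. We write $\nabla^h\psi=(Y_i\psi)_i$, and $Y^\gamma$ for a product of $|\gamma|$ of these fields. Put
\[
[\psi]_l=\sum_{|\gamma|\le l}\|(\ve Y)^\gamma\psi\| .
\]
We choose $\chi$ so that $\tilde\chi=(1-\chi^2)^{1/2}$ is smooth. For $v\in C_c^\infty(\Omega)$ we regard $\bar v=\chi v$ as a function on $N\Gamma$ and set
\[
v_j=\Pi_j\bar v,\qquad v_-=\Pi_-\bar v,\qquad v^\perp=\bar v-v_0 .
\]
The projections act in the variable $\zeta=z/\ve$.

\subsection{Energy estimates}

Let $\ell(v)=\frac12\big(\ve^2g^{-1}(dv,dv)-Vv^2\big)$. For $v\in C_c^\infty(\Omega)$ and any vector field $Z$, integration by parts gives
\[
\langle Lv,Zv\rangle=\int\Big(\ell(v)\dv_\omega Z+\tfrac12\ve^2(\mathcal L_Zg^{-1})(dv,dv)-\tfrac12(ZV)v^2\Big)d\omega ,
\]
where $\mathcal L$ is the Lie derivative. With $Z=e^{-\la\tau}X$ this becomes
\begin{equation}\label{id}
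\la\int e(v)\,e^{-\la\tau}d\omega=-\langle Lv,Xv\rangle_\la+\int e_1(v)\,e^{-\la\tau}d\omega ,
\end{equation}
where
\begin{align*}
e(v)&=\tfrac12\big(\ve^2a(dv,dv)-Vv^2\big),\qquad a=g^{-1}-X\otimes\nabla\tau-\nabla\tau\otimes X,\\
e_1(v)&=\ell(v)\dv_\omega X+\tfrac12\ve^2(\mathcal L_Xg^{-1})(dv,dv)-\tfrac12(XV)v^2 .
\end{align*}
The tensor $a$ is positive definite, because $X$ and $-\nabla\tau$ are timelike and $X\tau=1$.

Our first lemma says that a quasimode cannot oscillate on scales much smaller than $\ve$.

\begin{lemma}\label{l.reg}
For $l\ge1$ and $v\in C_c^\infty(\Omega)$,
\[
\|v\|_{H^l_\ve}\le C_l\big(\|v\|+\ve^{-1}\|Lv\|_{H^{l-1}_\ve}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{XV}, we have $e(v)\ge c|\ve Dv|^2-Cv^2$ and $|e_1(v)|\le C(|\ve Dv|^2+v^2)$. For large $\la$, identity \eqref{id} therefore gives
\begin{equation}\label{crude}
\|v\|_{H^1_{\ve,\la}}\le C\|v\|_\la+C\la^{-1/2}\ve^{-1}\|Lv\|_\la .
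\end{equation}
This proves the case $l=1$.

Let $l\ge2$. By \eqref{XV}, $\|[L,(\ve X)^{l-1}]v\|_\la\le C\ve\|v\|_{H^l_{\ve,\la}}$. Applying \eqref{crude} to $(\ve X)^{l-1}v$, we get
\[
\|(\ve X)^lv\|_\la\le C\|v\|_{H^{l-1}_{\ve,\la}}+C\ve^{-1}\|Lv\|_{H^{l-1}_{\ve,\la}}+C\la^{-1/2}\|v\|_{H^l_{\ve,\la}} .
\]
No nonzero null covector annihilates $X$. Hence $(X^l,D^{l-2}\Box_\omega)$ is an overdetermined elliptic system, and
\[
\|v\|_{H^l}\le C\big(\|X^lv\|+\|\Box_\omega v\|_{H^{l-2}}+\|v\|_{H^{l-1}}\big).
\]
Apply this to $e^{-\la\tau/2}v$, multiply by $\ve^l$ and use \eqref{qb}. If $\ve\la\le1$, we obtain
\[
\|v\|_{H^l_{\ve,\la}}\le C\big(\|(\ve X)^lv\|_\la+\|Lv\|_{H^{l-2}_{\ve,\la}}+\|v\|_{H^{l-1}_{\ve,\la}}\big).
\]
We combine the two weighted bounds, fix $\la$ large, and conclude by induction on $l$.
\end{proof}

The next lemma uses the spectral structure of $H$. Define
\[
E_\la(v)^2=\|\tilde\chi v\|^2_{H^1_{\ve,\la}}+\|\ve\nabla^h\bar v\|_\la^2+\|v^\perp\|_\la^2+\|\ve\pp_zv^\perp\|_\la^2+\ve^2\|v\|_\la^2 .
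\]
Since $X\chi=0$, we have
\begin{equation}\label{XE}
\|\ve Xv\|_\la\le CE_\la(v).
\end{equation}

\begin{lemma}\label{l.coer}
If $\delta$ is small enough, there are $\la_0$ and $C$ such that, for $\la\ge\la_0$ and $v\in C_c^\infty(\Omega)$,
\[
E_\la(v)^2\le C\|v_-\|_\la^2+C\la^{-1}|\langle Lv,Xv\rangle_\la| .
\]
\end{lemma}

\begin{proof}
{\bf 1.} Since $\chi\,d\chi+\tilde\chi\,d\tilde\chi=0$, we have pointwise
\[
e(v)=e(\bar v)+e(\tilde\chi v)+O(\ve^2v^2),
\]
and likewise for $e_1$. On the support of $\tilde\chi$ we have $V\le f'(0)/2<0$. So $e(\tilde\chi v)$ is comparable to $|\ve D(\tilde\chi v)|^2+(\tilde\chi v)^2$, and a multiple of it bounds $|e_1(\tilde\chi v)|$.

{\bf 2.} In the tube, $X$ is horizontal and $\pp_z\tau=0$. Thus \eqref{metric} gives $a^{ij}=\delta^{ij}+O(|z|^2)$ and $a^{bi}=O(|z|^2)$. Moreover $\dv_\omega X$ depends only on $y$, the tensor $\sum\pp_i\otimes\pp_i$ is invariant under the flow of $X$, and the vertical part of $[X,X_a]$ is $O(|z|)$. So the mixed components of $\mathcal L_Xg^{-1}$ are $O(|z|)$ and its vertical components are $O(|z|^2)$.

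Put $e_0=|\ve\pp_z\bar v|^2-f'(Q)\bar v^2$. Using \eqref{expV}, we find
\begin{align*}
2e(\bar v)&\ge e_0+c|\ve\nabla^h\bar v|^2-\ve V_1\bar v^2-C_0|z|^2|\ve\pp_z\bar v|^2-C\ve^2\bar v^2,\\
2e_1(\bar v)&=e_0\dv_\omega X-\ve(V_1\dv_\omega X+XV_1)\bar v^2\\
&\qquad+O\big(|\ve\nabla^h\bar v|^2+|z|^2|\ve\pp_z\bar v|^2+\ve^2\bar v^2\big),
\end{align*}
with $c$ and $C_0$ independent of $\delta$.

{\bf 3.} We integrate over one fibre, whose $L^2(dz)$ norm we denote by $|\cdot|_y$. Put $\nu^2=|v^\perp|_y^2+|\ve\pp_zv^\perp|_y^2$. By \eqref{gap} and $Hv_0=0$,
\[
c\nu^2-C|v_-|_y^2\le\int e_0\,dz,\qquad\Big|\int e_0\,dz\Big|\le C\nu^2 .
\]
The function $v_0^2$ is even in $z$, while $V_1$ and $XV_1$ are odd. Hence the terms containing $V_1$ contribute at most $C\ve\nu|\bar v|_y$. Finally, $v_0$ decays on the scale $\ve$, so
\[
\int|z|^2|\ve\pp_z\bar v|^2dz\le8\delta^2\nu^2+C\ve^2|\bar v|_y^2 .
\]
We fix $\delta$ so that $8C_0\delta^2$ is small compared with $c$. The weight is constant on fibres, so integration in $y$ and Step 1 give
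\begin{gather*}
\int e(v)e^{-\la\tau}d\omega\ge cE_\la(v)^2-C\|v_-\|_\la^2-C\ve^2\|v\|_\la^2,\\
\Big|\int e_1(v)e^{-\la\tau}d\omega\Big|\le CE_\la(v)^2 .
\end{gather*}

{\bf 4.} Integration by parts gives $\la\|v\|_\la^2=\langle v,2Xv+v\dv_\omega X\rangle_\la$. With \eqref{XE} this yields $\ve\|v\|_\la\le C\la^{-1}E_\la(v)$ for large $\la$. Inserting these bounds in \eqref{id} proves the lemma.
\end{proof}

\subsection{The structure of quasimodes}

The next proposition is the main point of the paper.

\begin{prop}\label{p.sign}
There is $c_*>0$ with the following property. If $\ve$ is small and $v\in C_c^\infty(\Omega)$ satisfies $\|v\|=1$ and $\|Lv\|_{H^6}\le\ve^3$, then
\[
-\ve^3\int(\pp_\ve q_\ve)\,v^2\,d\omega\ \ge\ c_* .
\]
\end{prop}

\begin{proof}
{\bf 1.} \emph{First bounds.} Set
\[
\alpha=\|v_-\|,\qquad\beta=\sum_{1\le|\gamma|\le4}\|(\ve Y)^\gamma\bar v\| .
\]
By Lemma \ref{l.reg}, $\|v\|_{H^7_\ve}\le C$. By Lemma \ref{l.coer} with $\la=\la_0$ and by \eqref{XE}, $\|\ve\nabla^h\bar v\|\le C(\alpha+\ve^2)$. Interpolating between $L^2$ and $H^6_\ve$, we get
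\begin{equation}\label{beta}
\beta\le C\|\ve\nabla^h\bar v\|_{H^3_\ve}\le C(\alpha^{1/2}+\ve).
\end{equation}
The projections commute with the $Y_i$, so $[v_j]_4\le C(\alpha+\beta)\le C$ for $j\ge1$.

{\bf 2.} \emph{Equations for the discrete modes.} For $0\le j\le m$ let $R_j=(\DD+\mu_j^2)v_j$. Apply $\Pi_j$ to $L\bar v=\chi Lv+[L,\chi]v$ and use \eqref{expL}:
\[
R_j=\Pi_j\big(\chi Lv+[L,\chi]v-\ve\Lambda\bar v-\ve V_1\bar v-\ve^2L_2\bar v\big).
\]
The commutator is supported in $|z|\ge\delta$, so its projection is $O(\ve^\infty)$. Also $\Pi_j$ absorbs powers of $\zeta$, and $\Lambda$ has no term of order zero. These estimates hold fibre by fibre, and therefore also with weights. We obtain
\begin{equation}\label{Rj}
[R_j]_{2,\la}\le C\ve\|v\|_\la+C_\la\,\ve(\beta+\ve).
\end{equation}
The first term comes from $V_1\bar v$, and its constant does not depend on $\la$. In particular $\|R_j\|\le C\ve$.

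{\bf 3.} \emph{Removing the forcing by the unstable modes.} The unstable modes force the other modes at order $\ve$. This is too large for Lemma \ref{l.coer} to give smallness, so we subtract the response explicitly. For $j\ge1$ let
\[
T_j=(H+\mu_j^2)^{-1}(1-\Pi_-)L_1 ,
\]
which is well defined because $H\ge0$ on the range of $1-\Pi_-$. Put
\[
\Phi=\sum_{j=1}^mT_jv_j,\qquad\Psi=v_-+\ve\Phi,\qquad w=v-\chi\Psi\in C_c^\infty(\Omega).
\]
Locally, $\Psi$ is a finite sum of products $b(y)U(y,z/\ve)$. Here $U$ is bounded in $\Sch$, and $b$ is a derivative $(\ve\pp_y)^\gamma$, $|\gamma|\le2$, of a coefficient of $v_-$ in a basis of eigenfunctions. So powers of $\zeta$ and derivatives in $\zeta$ cost nothing, and the contributions of $\Psi$ from $|z|\ge\delta$ are $O(\ve^\infty)$.

By the definition of $T_j$,
\[
(\DD-H)T_jv_j=-(1-\Pi_-)L_1v_j+T_jR_j+[\DD,T_j]v_j .
\]
Thus \eqref{expL} gives $L\Psi=G_-+G$ for $|z|\le2\delta$, where
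\begin{align*}
G_-&=(\DD-H)v_-+\ve\Pi_-L_1v_-,\\
G&=\ve\sum_{j=1}^m\big(T_jR_j+[\DD,T_j]v_j\big)+\ve^2L_1\Phi+\ve^2L_2\Psi .
\end{align*}
Note that $G_-=\Pi_-G_-$ and $\|G_-\|\le C$.

Next, $[\DD,T_j]=(H+\mu_j^2)^{-1}(1-\Pi_-)[\DD,L_1]$. Commuting a field $\ve Y_i$ with a coefficient gains a factor $\ve$. So does commuting two such fields, since $[Y_i,Y_{i'}]$ is a horizontal lift plus an infinitesimal rotation of the fibres. Hence $\|[\DD,T_j]v_j\|\le C\ve[v_j]_3$. The last two terms of $G$ are bounded by $C\ve^2[v_-]_4$, and $\|T_jR_j\|_\la\le C[R_j]_{2,\la}$. From \eqref{Rj} we conclude that
\begin{equation}\label{G}
\|\chi G\|_\la\le C\ve^2\|v\|_\la+C_\la\,\ve^2(\alpha+\beta+\ve).
\end{equation}

{\bf 4.} \emph{The energy of $w$.} Since $\Pi_-\Psi=v_-$, we have $w_-=\Pi_-\big((1-\chi^2)\Psi\big)$. So $w_-$ and $Xw_-$ are $O(\ve^\infty)$ in $L^2$. The large term $G_-$ therefore drops out of the energy identity:
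\[
\langle\chi G_-,Xw\rangle_\la=\langle G_-,X\bar w\rangle_\la=\langle G_-,Xw_-\rangle_\la=O(\ve^\infty).
\]
We have $Lw=Lv-\chi G_--\chi G+O(\ve^\infty)$ in $L^2$. Lemma \ref{l.coer}, together with \eqref{XE} and \eqref{G}, gives
\begin{equation}\label{Ew}
\ve\|w\|_\la\le E_\la(w)\le C\la^{-1}\ve\|v\|_\la+C_\la\,\ve(\alpha+\beta+\ve).
\end{equation}
On the other hand $\|v\|_\la\le\|w\|_\la+C_\la(\alpha+\ve)$. We now fix $\la\geq\la_0$ so that $C\la^{-1}\le\frac12$ in \eqref{Ew}. Then $1=\|v\|\le C(\alpha+\beta+\ve)$, and \eqref{beta} shows that
\begin{equation}\label{alpha}
\|v_-\|=\alpha\ge c>0 .
\end{equation}
Moreover \eqref{Ew} gives $E_\la(w)\le C\ve$. Since $\bar v=\bar w+v_-+O(\ve)$ in $L^2$, it follows that
\begin{equation}\label{dec}
\|\tilde\chi v\|+\Big\|\bar v-\sum_{j=0}^mv_j\Big\|\le C\ve .
\end{equation}

{\bf 5.} \emph{The virial identity.} The function $\ve^3\pp_\ve q_\ve$ is bounded, and for $|z|\le2\delta$,
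\[
-\ve^3\pp_\ve q_\ve=B(z/\ve)+O(\ve),\qquad B=2f'(Q)+\zeta\cdot\nabla\big(f'(Q)\big).
\]
Thus \eqref{dec} gives
\[
-\ve^3\int(\pp_\ve q_\ve)v^2\,d\omega=\sum_{i,j=0}^m\langle Bv_i,v_j\rangle+O(\ve).
\]
Since $B$ is radial, it commutes with the symmetric operator $\DD$. Hence
\[
(\mu_i^2-\mu_j^2)\langle Bv_i,v_j\rangle=\langle BR_i,v_j\rangle-\langle Bv_i,R_j\rangle=O(\ve),
\]
so the terms with $i\ne j$ are $O(\ve)$.

If $H\psi=-\mu^2\psi$, then $\psi(\zeta/s)$ is an eigenfunction of $-\Delta-s^{-2}f'(Q(\zeta/s))$ with eigenvalue $-\mu^2/s^2$. Differentiate this relation at $s=1$ and pair it with $\psi$. The result is $\int B\psi^2=2\mu^2\int\psi^2$. Therefore
\[
-\ve^3\int(\pp_\ve q_\ve)v^2\,d\omega=2\sum_{j=1}^m\mu_j^2\|v_j\|^2+O(\ve),
\]
and \eqref{alpha} completes the proof.
\end{proof}

\subsection{The resonant values of $\ve$}

Put $M=N+3n+7$. Let $\RR$ be the set of $\ve\in(0,\ve_0)$ for which some $v\in C_c^\infty(\Omega)$ satisfies
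\begin{equation}\label{res}
\|v\|=1,\qquad\|K_\ve v\|_{H^6}<\ve^M .
\end{equation}
This set is open. For such $v$, Proposition \ref{p.sign} applies.

\begin{lemma}\label{l.count}
If $\ve_0$ is small, then $\RR$ satisfies \eqref{thin}.
\end{lemma}

\begin{proof}
Let $d=n+1$, let $s$ be small, and let $\mathcal J\subset[s/2,s]$ be an interval of length at most $s^{d+3}$. We claim that $\RR\cap\mathcal J$ does not contain $p=\lceil s^{-d-1}\rceil$ points with mutual distances at least $s^{M-d}$.

Suppose that $\ve_1,\dots,\ve_p$ are such points, with functions $v^1,\dots,v^p$ as in \eqref{res}. By the symmetry of $\Box_\omega$,
\[
\int(q_{\ve_i}-q_{\ve_j})v^iv^j\,d\omega=\langle K_{\ve_i}v^i,v^j\rangle-\langle v^i,K_{\ve_j}v^j\rangle=O(s^M).
\]
Let $b$ be the bounded function $-\ve^3\pp_\ve q_\ve$ at $\ve=\ve_1$. Divide the last identity by $\ve_i-\ve_j$ and use the bound \eqref{qb} for $\pp_\ve^2q_\ve$. For $i\ne j$ this gives
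\[
|\langle bv^i,v^j\rangle|\le Cs^3\big(s^d+s^{-4}s^{d+3}\big)\le Cs^{d+2}.
\]
Proposition \ref{p.sign} and \eqref{qb} give $\langle bv^i,v^i\rangle\ge c_*-Cs^{d+2}$. So for $v=\sum a_iv^i$ with $a\in\R^p$,
\[
C\|v\|^2\ge\langle bv,v\rangle\ge(c_*-Cps^{d+2})|a|^2\ge\tfrac12c_*|a|^2 .
\]
In particular the $v^i$ are linearly independent. By \eqref{qb} again,
\[
\|K_{\ve_1}v\|\le C\sqrt p\,(s^M+s^{-3}s^{d+3})|a|\le C\|v\| .
\]
Lemma \ref{l.reg} with $l=1$ now shows that $\|v\|_{H^1}\le Cs^{-1}\|v\|$ on a subspace of $C_c^\infty(\Omega)$ of dimension $p$. By the min-max principle and Weyl's law, such a subspace has dimension at most $Cs^{-d}$. This is a contradiction for small $s$, and the claim follows.

Taking a maximal separated subset of $\RR\cap\mathcal J$, we get $|\RR\cap\mathcal J|\le2ps^{M-d}$. We can cover $[s/2,s]$ by $Cs^{-d-2}$ intervals $\mathcal J$, so
\[
|\RR\cap[s/2,s]|\le Cs^{M-3d-3}=Cs^{N+1}.
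\]
Summation over dyadic intervals gives \eqref{thin}.
\end{proof}

\subsection{Proof of Proposition \ref{p.inv}}

Let $\ve\in(0,\ve_0)\setminus\RR$, so that
\begin{equation}\label{nonres}
\|v\|\le\ve^{-M}\|K_\ve v\|_{H^6}\qquad\text{for all }v\in C_c^\infty(\Omega).
\end{equation}
We first remove the loss of derivatives, and then use duality. In this proof, $a\lesssim b$ means $a\le C\ve^{-\kappa}b$ with an exponent $\kappa$ that depends only on $M$ and $\sigma$.

{\bf 1.} We use the following standard fact \cite[\S23.2]{H}. For every real $r$, the forward solution operator of $\Box_\omega$ maps $H^r_{\rm loc}$ distributions supported in $\{t\ge0\}$ continuously to $H^{r+1}_{\rm loc}$ distributions supported in $\{t\ge0\}$. Let $\GG$ be this operator, followed by a cutoff in time that equals $1$ for $t\le T+2t_0$ and $0$ for $t\ge T+3t_0$. Put $A=-\GG q_\ve$. By \eqref{qb}, for integers $r$ and functions supported in $\{0\le t\le T+3t_0\}$,
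\[
\|A\psi\|_{H^{r+1}}\le C\ve^{-2-|r|}\|\psi\|_{H^r}.
\]

Let $v\in C_c^\infty((0,T)\times\Sigma)$ and $\xi=K_\ve v$, so that $v-Av=\GG\xi$. Put $p=2\sigma+13$ and $\tilde v=A^pv$. Then
\[
v-\tilde v=\sum_{i=0}^{p-1}A^i\GG\xi,\qquad K_\ve\tilde v=-q_\ve A^{p-1}\GG\xi\quad\text{for }t<T+2t_0 .
\]
Choose $\psi(t)$ equal to $1$ for $t\le T$ and to $0$ for $t\ge T+t_0$. We obtain
\[
\|v-\tilde v\|_{H^{1-\sigma}}+\|\psi K_\ve\tilde v\|_{H^6}\lesssim\|\xi\|_{H^{-\sigma}},\qquad\|\tilde v\|_{H^{\sigma+13}}\lesssim\|v\|_{H^{-\sigma}} .
\]
Since $[\Box_\omega,\psi]v=0$, the first bound controls $[\Box_\omega,\psi]\tilde v$ in $H^{-\sigma}$. The second controls it in $H^{\sigma+12}$. By interpolation,
\[
\|K_\ve(\psi\tilde v)\|_{H^6}\lesssim\|\xi\|_{H^{-\sigma}}+\|\xi\|_{H^{-\sigma}}^{1/2}\|v\|_{H^{-\sigma}}^{1/2}.
\]
Apply \eqref{nonres} to $\psi\tilde v\in C_c^\infty(\Omega)$, write $v=\psi\tilde v+\psi(v-\tilde v)$, and use Young's inequality. This gives
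\begin{equation}\label{dual}
\|v\|_{H^{-\sigma}}\le C\ve^{-M'}\|K_\ve v\|_{H^{-\sigma}},
\end{equation}
where $M'$ depends only on $M$ and $\sigma$.

{\bf 2.} Let $\eta\in H^\sigma(\MM_T)$. By \eqref{dual}, the functional $K_\ve v\mapsto\langle\eta,v\rangle$ is well defined on $K_\ve C_c^\infty((0,T)\times\Sigma)\subset H^{-\sigma}$. Its norm is at most $C\ve^{-M'}\|\eta\|_{H^\sigma(\MM_T)}$. Extend it by continuity to the closure of this subspace, and by zero on the orthogonal complement. The extension is represented by a function $\phi\in H^\sigma$ that depends linearly on $\eta$ and obeys the same bound. Since $K_\ve$ is symmetric, $K_\ve\phi=\eta$ in $(0,T)\times\Sigma$. We set $\TT_\ve\eta=\phi|_{\MM_T}$. \qed

\section{The proofs of the main results}

\subsection{Proof of Theorem \ref{t2}}

Let $\sigma=N+n+3$, and let $M'$ be given by Proposition \ref{p.inv}. Since $M'$ does not depend on $J$, we may now choose
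\[
M''=N+M'+\sigma+3,\qquad J\ge M''+M'+\sigma+2 .
\]
Let $\ve\notin\RR$. The function $u=u^*_\ve+\theta^{-1}\phi$ solves \eqref{eqP} if
\begin{equation}\label{fix}
\phi=-\ve^{-2}\,\TT_\ve\big[\theta S(u^*_\ve)+\theta\mathcal N(\theta^{-1}\phi)\big],
\end{equation}
where $\mathcal N(\phi)=f(u^*_\ve+\phi)-f(u^*_\ve)-f'(u^*_\ve)\phi$.

The space $H^\sigma(\MM_T)$ is an algebra, $u^*_\ve$ is uniformly bounded, and $\|u^*_\ve\|_{H^\sigma}\le C\ve^{-\sigma}$. Taylor's formula and Moser's inequality give, on bounded subsets of $H^\sigma$,
\[
\|\mathcal N(\phi_1)-\mathcal N(\phi_2)\|_{H^\sigma}\le C\ve^{-\sigma}\big(\|\phi_1\|_{H^\sigma}+\|\phi_2\|_{H^\sigma}\big)\|\phi_1-\phi_2\|_{H^\sigma}.
\]
So on the ball $\|\phi\|_{H^\sigma}\le\ve^{M''}$, the right-hand side of \eqref{fix} has Lipschitz constant $O(\ve^{N+1})$. By \eqref{err}, its value at $\phi=0$ is $O(\ve^{M''+1})$. It therefore has a fixed point in this ball. Sobolev embedding gives $\|u-u^*_\ve\|_{C^N}\le\frac12\ve^N$.

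For fixed $\ve$, the Cauchy problem for \eqref{eqP} is locally well posed in $H^{\sigma-1}\times H^{\sigma-2}$, and higher regularity persists. Replace the data of $u$ at $t=0$ by sufficiently close smooth data. By continuous dependence, we obtain a smooth solution on $\MM_T$ satisfying \eqref{closer}, and hence \eqref{close}. \qed

\subsection{Proof of Corollary \ref{cor}}

Put $\varphi=W^{1/(p-1)}$, $u=\varphi\tilde u$ and $\tilde g=Wg$. After division by $W\varphi$, the equation becomes \eqref{eqP} for $\tilde u$ and the metric $\tilde g$, with
\[
f(\tilde u)=-\tilde u+\tilde u^p,\qquad\rho=W^{\frac{p+1}{p-1}-\frac{n+1}2},\qquad c_0=\frac{\Box_g\varphi}{W\varphi}.
\]
Since $\dim\Gamma=n+1-k$, the $\rho$-weighted volume of $\Gamma$ for $\tilde g$ is \eqref{AMN}. So Theorem \ref{t2} applies. The Fermi coordinates of the two metrics satisfy $|\tilde z|_{\tilde g}=W(y)^{1/2}|z|+O(|z|^2)$, and the stated formula follows from the decay of $Q$. \qed

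\subsection{Proof of Theorem \ref{t1}}\label{s.mink}

{\bf 1.} After shrinking $I$, we may assume that $\Gamma$ and the support of $\chi$ lie in $\{|x|<R-1\}$. Embed the ball $\{|x|<R+2T+4\}$ in a flat torus, and apply Theorem \ref{t2} there with $P=\Box$ and with $N'=2N+n+3$ in place of $N$. For $\ve\notin\RR$ this gives a solution $u$ on the torus.

Take a cutoff that equals $1$ on $\{R\le|x|\le R+2T+2\}$ and is supported in $\{R-1<|x|<R+2T+3\}$. Multiply the initial data of $u$ by it, and let $u^{\rm ext}$ be the solution of \eqref{eq} on $\R^n$ with the resulting data. Its linear Klein--Gordon energy norm
\[
\mathcal E=\big(\|\pp_{t,x}u^{\rm ext}\|_{H^{N'-1}}^2+\ve^{-2}|f'(0)|\,\|u^{\rm ext}\|^2_{H^{N'-1}}\big)^{1/2}
\]
is initially $O(\ve^{N'-1})$, and satisfies $\mathcal E'\le C\mathcal E^2$ while it is at most $1$. Thus $u^{\rm ext}$ exists on $[0,T]$, with $\mathcal E=O(\ve^{N'-1})$. By the equation, each further time derivative costs at most $\ve^{-1}$. Hence $\|u^{\rm ext}\|_{C^N}\le C\ve^{N+1}$.

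By finite speed of propagation, $u^{\rm ext}$ has compact support in space, and $u^{\rm ext}=u$ for $R+T<|x|<R+T+2$. We use $u$ inside this shell and $u^{\rm ext}$ outside it. For $\ve\notin\RR$ this gives a solution $u_\ve$ on $[0,T]\times\R^n$ with $\|u_\ve-u_\ve^*\|_{C^N}\le C\ve^{N+1}$.

{\bf 2.} Now let $\ve$ be any small number. By \eqref{thin} there is $\ve'\notin\RR$ with $\ve-2\ve^{N'}<\ve'<\ve$. Put $\kappa=\ve'/\ve$. Then $u_{\ve'}(\kappa t,\kappa x)$ solves \eqref{eq} with parameter $\ve$ on $[0,T]\times\R^n$. Since $1-\kappa\le2\ve^{N'-1}$, the formula for $u^*_\ve$ gives
\[
\|u^*_{\ve'}(\kappa\,\cdot)-u^*_\ve\|_{C^N}\le C\ve^{N'-N-2}\le C\ve^{N+1}.
\]
So the rescaled solution satisfies \eqref{closer} and \eqref{close}. \qed

\appendix

\section{Necessity of minimality}\label{app}

For completeness we include the converse statement. The argument is the usual passage to the limit in the conservation law for the stress-energy tensor; compare \cite{BNO}.

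\begin{prop}
Let $u_\ve$ be uniformly bounded $C^2$ solutions of \eqref{eqP} on $\MM_T$, for a sequence $\ve\to0$. Suppose that
\[
\ve^{-k}\int_{\MM_T}|u_\ve-Q_\ve|^2+\ve^2|D(u_\ve-Q_\ve)|^2\longrightarrow0 .
\]
Then $\Gamma$ is $\rho$-minimal in $\{0<t<T\}$.
\end{prop}

The solutions constructed above satisfy this hypothesis when $N>k/2$.

\begin{proof}
Let $F'=f$ with $F(0)=0$, and let $Z$ be a vector field with compact support in $\{0<t<T\}$. Multiply \eqref{eqP} by $\rho\,Zu_\ve$ and integrate by parts:
\begin{multline*}
\int\Big[\big(\tfrac12\ve^2g(\nabla u_\ve,\nabla u_\ve)-F(u_\ve)\big)\dv_g(\rho Z)-\ve^2\rho\,g(\nabla_{\nabla u_\ve}Z,\nabla u_\ve)\Big]\vol_g\\
=O\Big(\ve^2\int u_\ve^2\Big).
\end{multline*}
Put $E_Q=\int(\pp_1Q)^2>0$. Radial symmetry and the Pohozaev identity give
\[
\int\pp_iQ\,\pp_jQ=E_Q\,\delta_{ij},\qquad\int\tfrac12|\nabla Q|^2-F(Q)=E_Q .
\]
Divide by $\ve^k$ and let $\ve\to0$. By the hypothesis, $u_\ve$ may be replaced by $Q_\ve$ in the limit. We obtain
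\[
E_Q\int_\Gamma\big(\rho\dv_\Gamma Z+Z\rho\big)\vol_\Gamma=0 .
\]
The integral is the first variation of $\int_\Gamma\rho\vol_\Gamma$ in the direction $Z$.
\end{proof}

\end{document}
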